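\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\G{{\mathbf G}}
\def\bL{{\mathbf L}}
\def\T{{\mathbf T}}
\def\q{{\mathfrak q}}
\def\fl{{\mathfrak l}}
\def\fu{{\mathfrak u}}
\def\fm{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\bk{{\backslash}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\lcm}{lcm}

\title[Cohomological representations and rational Levi subgroups]{Cohomological representations and rational Levi subgroups of classical groups}
\author{Claude}
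\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Cossutta showed by theta lifting that certain cohomological
representations of $U(a,b)$ occur for a well chosen lattice. We fix an
arbitrary arithmetic form, not of triality type, of a classical real group
with a compact Cartan subgroup, and we determine all the cohomological
representations that occur for its congruence subgroups. The representation
$A_\q(\lambda)$ occurs if and only if $\q$ can be chosen so that its Levi
subgroup is defined over the number field. For instance, a compact arithmetic
ball quotient has a congruence cover with primitive cohomology in degree $k$
if and only if it contains a compact totally geodesic complex submanifold of
codimension $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field and $v_0$ a real place of $F$. Let $E$
be either $F$ or a totally imaginary quadratic extension of $F$. Let $B$ be a
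central simple $E$-algebra with an involution $*$ whose fixed field in $E$ is
$F$, and let $\G$ be the identity component of the $F$-group
$\{g\in B\mid gg^*=1\}$. We assume that $\G(F_v)$ is compact at the real
places $v\neq v_0$, and that the identity component $G$ of $\G(F_{v_0})$ is
non compact and has a compact Cartan subgroup. There are four types:
$$
\begin{array}{c|l|l}
\text{type}&\G\text{ over }\overline F&G\\ \hline
A&GL_n&U(a,b)\\
B&SO_{2n+1}&SO_0(2a,2b+1)\\
C&Sp_{2n}&Sp_{2n}(\R),\ Sp(a,b)\\
D&SO_{2n},\ n\geq 3&SO_0(2a,2b),\ SO^*(2n).
\end{array}
$$
In type $A$ we write $d$ for the index of $B$; it divides $n$. In type $D$ we
write $\delta\in F^\times/F^{\times 2}$ for the discriminant. It is trivial
exactly when $\G$ is an inner form of the split group, and its sign at every
real place is $(-1)^n$. Up to the centre and to commensurability, every
arithmetic lattice of $G$ comes from such a $\G$, except for the lattices of
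triality type in $D_4$.

For a lattice $\Gamma$ of $G$, let $m(\pi,\Gamma)$ be the multiplicity of an
irreducible representation $\pi$ in the discrete part of $L^2(\Gamma\bk G)$.
We say that $\pi$ \emph{occurs for} $\G$ if $m(\pi,\Gamma)\neq 0$ for some
congruence subgroup $\Gamma\subset\G(F)\cap G$. By Matsushima's formula, the
cohomology of a cocompact $\Gamma$ is governed by the multiplicities of the
representations $A_\q(\lambda)$ of Vogan and Zuckerman \cite{VZ}. Here
$\q=\fl\oplus\fu$ is a theta stable parabolic algebra with Levi subgroup
$L\subset G$, and $\lambda$ is the differential of a unitary character of $L$
which is dominant for $\fu$. The basic problem is to decide which
$A_\q(\lambda)$ occur.

Two kinds of results are known. The first kind constructs representations.

\begin{theo}[\cite{Li}]
Let $G=U(a,b)$. If $L$ is the product of $U(x,y)$ and a compact group, with
$2(x+y)>a+b$, then $A_\q(0)$ occurs for a suitable $\G$ with $d=1$.
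\end{theo}

Cossutta \cite{Co} iterated the theta lift, and obtained the same conclusion
for the algebras $\q$ that he calls convergent. The second kind of result
shows that the answer depends on $\G$, and not only on $G$. For $n=3$ the
following theorem is due to Rogawski \cite{Ro}.

\begin{theo}[\cite{Cl}]\label{clozel}
Let $G=U(n-1,1)$ and $d=n$, and suppose that at each finite place $B$ is split
or is a division algebra. If a congruence quotient of the ball has primitive
cohomology in degree $k$, then $n-k$ divides $n$.
\end{theo}

We solve the problem for every $\G$ and every $A_\q(\lambda)$. Some notation
is needed. In the standard representation, $L$ decomposes as
$$L=U(a_1,b_1)\times\dots\times U(a_r,b_r)\times L_0.$$
The factor $L_0$ is absent in type $A$. Otherwise it has the type of $G$ and
some rank $n_0$. In type $D$ a factor $SO(2)$ is counted as $U(1)$, so that
$n_0\neq 1$. Put $n_i=a_i+b_i$. Among $n_1,\dots,n_r$, let $m_k$ be the number
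of those equal to $k$, and let $t$ be the number of odd ones.

\begin{defi}
The group $L$ is \emph{rational} if its Lie algebra is $G$-conjugate to that
of $\bL(F_{v_0})$ for a connected $F$-subgroup $\bL$ of $\G$. It satisfies
\emph{condition} (C) if:
\begin{itemize}
\item in type $A$, $d$ divides $km_k$ for every $k$;
\item in type $D$ with $n_0=t=0$, $\delta$ is a square;
\item in type $D$ with $n_0=0$ and $t=1$, the algebra $B_v$ is split at every
finite place $v$ where $\delta$ is a square, and so is the group $\G_v$ if
$r=1$.
\end{itemize}
In all other cases the condition is empty.
\end{defi}

A \emph{presentation} of $\pi$ is a pair $(\q,\lambda)$ as above with
$\pi\simeq A_\q(\lambda)$. There may be several, and their Levi subgroups
differ by compact factors. Our main theorem is the following.

\begin{theo}\label{main}
Let $\pi$ be a representation of $G$ of the form $A_\q(\lambda)$. The
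following are equivalent.
\begin{enumerate}
\item[(i)] $\pi$ occurs for $\G$.
\item[(ii)] $\pi$ has a presentation whose Levi subgroup is rational.
\item[(iii)] $\pi$ has a presentation whose Levi subgroup satisfies
\textup{(C)}.
\end{enumerate}
\end{theo}

In particular every $A_\q(\lambda)$ occurs in types $B$ and $C$, and in type
$A$ when $d=1$. A rational $L$ gives a totally geodesic submanifold of finite
volume. The implication (i)$\Rightarrow$(ii) therefore says that cohomology
cannot exist without such submanifolds. For ball quotients we obtain the
following statement, which extends theorem \ref{clozel} to all $B$ and gives
its converse.

\begin{theo}\label{ball}
Let $G=U(n-1,1)$ and suppose that $\G$ is anisotropic. Let $0\leq k\leq n-1$
and $j=n-k$.
\begin{enumerate}
\item Let $p+q=k$. Some congruence quotient of the ball has primitive
cohomology of type $(p,q)$ if and only if
$$1+\lfloor p/j\rfloor+\lfloor q/j\rfloor\geq d/\gcd(d,j).$$
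\item Some congruence quotient has primitive cohomology in degree $k$ if and
only if $\lcm(d,j)\leq n$. This holds if and only if the congruence quotients
contain a compact immersed totally geodesic complex submanifold of codimension
$k$.
\end{enumerate}
\end{theo}

The proof uses the stable trace formula and the results of Arthur \cite{Ar3}
and Mok \cite{Mok} for quasi-split groups. These are unconditional by
\cite{AGIKMS} and \cite{HD}. A multiplicity formula for general inner forms is
announced in \cite[ch.~9]{Ar3} and \cite{KMSW}. Ta\"\i bi \cite{Ta} proved it,
in regular weight, for orthogonal and symplectic groups that are quasi-split
at all finite places, and for these groups the occurrence problem can be
treated with his formula. Our $\G$ may be arbitrarily ramified. We use neither
a multiplicity formula for $\G$ nor packets for its $p$-adic points.

For existence, we build a parameter from Hecke characters so that its stable
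character survives on every $\G_v$. We then remove endoscopy with a
stabilizing function in the sense of Labesse \cite{Lab}. For vanishing, we
follow \cite{BMM} in reading the stable trace formula term by term, and we
look at the support of the local characters. In type $D$, Arthur's results
only concern test functions invariant under the outer automorphism, and this
automorphism need not exist on $\G$. Lemmas \ref{twopackets} and
\ref{inversion} get around this difficulty.

Conditions (i) and (ii) make sense for other groups. For example, the
vanishing theorem of Bergeron and Clozel \cite{BC} for triality forms of
$SO(7,1)$ concerns a Levi subgroup which is not rational. We prove nothing
here about exceptional groups, triality forms, groups without a compact Cartan
subgroup, or non congruence subgroups.

Section \ref{sArthur} collects the results on Arthur parameters that we use,
and section \ref{sAq} those on the packets of the $A_\q(\lambda)$. The
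equivalence of (ii) and (iii) is proved in section \ref{sLevi}, and that of
(i) and (iii) in section \ref{sProof}. The last section contains the geometric
applications.

\section{Arthur parameters}\label{sArthur}

\subsection{Parameters and stable characters}
Let $H$ be one of the quasi-split groups $U_n$, $SO_{2n+1}$, $Sp_{2n}$,
$SO_{2n}^\delta$ over $F$. Its dual group has a standard representation, of
dimension $N=n$, $2n$, $2n+1$, $2n$ respectively. Let $\tau$ be the pinned
outer automorphism of $H$ in type $D$, and the identity in the other types. A
test function on $H(F_v)$ is \emph{symmetric} if its stable orbital integrals
are $\tau$-invariant. An adelic function is symmetric if it is so at every
place. We write $\sigma_k$ for the irreducible representation of $SL_2(\C)$ of
dimension $k$, and $\omega_x$ for the quadratic character attached to
$x\in F^\times$.

\begin{defi}
A \emph{discrete parameter} of $H$ is a formal sum
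$\psi=\boxplus_j\,\mu_j\boxtimes\sigma_{k_j}$ of total dimension $N$, with the
following properties. The $\mu_j$ are self-dual (in type $A$, conjugate
self-dual) cuspidal representations of general linear groups over $E$. The
pairs $(\mu_j,k_j)$ are distinct. Each summand has the sign of the standard
representation, which is $(-1)^{n-1}$ in type $A$. The determinant of $\psi$
is $1$ in type $C$ and $\omega_\delta$ in type $D$.
\end{defi}

Such a $\psi$ has localizations $\psi_v$, defined up to $\tau$. Arthur and Mok
attach to $\psi_v$ a non zero stable virtual character $\eta_{\psi_v}$ on
symmetric functions (\cite[\S2.2]{Ar3}, \cite[\S3.2]{Mok}). At a finite place
we view it as a $\tau$-invariant function on the regular set. It has the
following properties.
\begin{enumerate}
\item[(P1)] If $\psi_v$ factors through a Levi subgroup $M$, then
$\eta_{\psi_v}$ is induced from $M$. It therefore vanishes on the regular
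classes that meet neither $M$ nor $\tau M$.
\item[(P2)] Let $v$ be finite, and let $\psi_v$ be bounded and trivial on the
Deligne $SL_2$. Let $\phi$ be the tempered parameter obtained by exchanging
the two factors $SL_2$. Then $\eta_{\psi_v}$ is, up to sign, the Aubert dual
of $\eta_\phi$ (\cite[\S7.1]{Ar3}, \cite{AGIKMS}).
\end{enumerate}

\begin{lemm}\label{elliptic}
In the situation of \textup{(P2)}, suppose that $\phi$ comes from a square
integrable parameter of a Levi subgroup $M$ whose conjugacy class is
$\tau$-stable. Then $\eta_{\psi_v}$ is non zero at some strongly regular
element which is elliptic in $M$.
\end{lemm}

\begin{proof}
The function $\eta_\phi$ is a positive multiple of the character of
$\Ind_M^H\pi_M$, where $\pi_M$ is a non zero direct sum of discrete series.
Aubert duality commutes with induction. It sends $\pi_M$ to $\pm\pi_M$ modulo
representations induced from smaller Levi subgroups. Hence
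$\eta_{\psi_v}=\pm\eta_\phi$ on the elliptic set of $M$. On this set
$\eta_\phi$ is a positive function times the character of
$\bigoplus_{w\in N_H(M)/M}w\pi_M$. By the orthogonality relations for discrete
series, that character does not vanish identically there.
\end{proof}

\subsection{The stable trace formula}
For an automorphic representation $\Pi$, let $c(\Pi)$ be the image, under the
standard representation, of its Satake parameters at almost all places and of
its infinitesimal characters at the real places. A discrete parameter $\psi$
has a similar invariant $c(\psi)$, which determines it. We call $c$
\emph{regular} if at each real place it is the infinitesimal character of an
algebraic representation.

Let $\G$ be an inner form of a quasi-split classical group $\G^*$, and let
$R_c^\G$ be the part of its discrete spectrum with invariant $c$. For regular
$c$, the stable trace formula (\cite{Ar2}, \cite[\S\S3.2--3.3]{Ar3}) reads
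\begin{equation}\label{stf}
\tr R^\G_c(f)=\sum_H\iota(\G,H)\sum_{c_H\mapsto c}S^H_{c_H}(f^H).
\end{equation}
The sum runs over the elliptic endoscopic groups $H=H_1\times H_2$, which are
products of quasi-split classical groups, with their usual $L$-embeddings. The
function $f^H$ is a transfer of $f$, and $\iota(\G,\G^*)=1$. Each
$c_H=(c_1,c_2)$ is regular, and $S^H_{c_H}=S^{H_1}_{c_1}\otimes S^{H_2}_{c_2}$
is a stable combination of characters.

Proper Levi subgroups do not contribute to the left side of (\ref{stf}).
Indeed a representation of a Levi subgroup that is fixed by a non trivial Weyl
element has a singular infinitesimal character; this argument is from
\cite{Ar1}.

\begin{theo}[{\cite[1.5.2, 4.1.2]{Ar3}, \cite[2.5.2, 5.1.2]{Mok}}]\label{AM}
Let $H$ be quasi-split and $c$ regular.
\begin{enumerate}
\item $R^H_c=0$ unless $c=c(\psi)$ for a discrete parameter $\psi$. In that
case the local components of its constituents lie, up to $\tau$, in the Arthur
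packets of the $\psi_v$.
\item For a discrete parameter $\psi$ there is $a_\psi\neq 0$ such that
$$S^H_{c(\psi)}(f)=a_\psi\prod_v\eta_{\psi_v}(f_v)$$
for every symmetric $f=\otimes f_v$.
\end{enumerate}
\end{theo}

\section{Representations $A_\q(\lambda)$}\label{sAq}

\subsection{Packets}
In this paragraph $v$ is a real place and all groups have a compact Cartan
subgroup. Put $\chi_p(z)=(z/|z|)^{2p}$ for $z\in\C^\times$. Given
$(\q,\lambda)$, let $p_i$ be the mean of the coordinates of $\lambda+\rho$ on
the $i$-th block of $L$. Modulo $2$, the integer $2p_i$ is congruent to
$n-n_i$ in type $A$, to $n_i$ in type $B$, and to $n_i-1$ in types $C$ and
$D$. In the standard representation, the parameters attached to $(\q,\lambda)$
are
\begin{equation}\label{AJpar}
\bigoplus_{i=1}^r\chi_{p_i}\otimes\sigma_{n_i}\quad(\text{type }A),\qquad
\psi^0\oplus\bigoplus_{i=1}^r\Ind_{W_\C}^{W_\R}\chi_{p_i}\otimes\sigma_{n_i}
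\quad(\text{types }B,C,D).
\end{equation}
Here $\psi^0$ is $\epsilon\otimes\sigma_{2n_0}$ in type $B$,
$\epsilon\otimes\sigma_{2n_0+1}$ in type $C$, and
$\epsilon\otimes\sigma_{2n_0-1}\oplus\epsilon'$ in type $D$, where it is
omitted if $n_0=0$. The quadratic characters $\epsilon,\epsilon'$ are subject
only to the condition on the determinant.

If $\psi$ is a discrete parameter and $c(\psi)$ is regular, then $\psi_v$ has
the form (\ref{AJpar}). Indeed the real exponents of each $\mu_{j,v}$ are half
integers, and they have absolute value less than $1/2$, so they vanish. The
shape then follows from the regularity of the infinitesimal character.

Let $\psi_v$ be attached to $(\q,\lambda)$. Adams and Johnson \cite{AJ} define
a packet $\Pi_{\psi_v}(\G_v)$ of representations of $\G(F_v)$. The
constituents of their restrictions to the identity component are exactly the
$A_{w\q}(w\lambda)$, with $w$ in the complex Weyl group. Let $\p$ be the non
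compact part of the complexified Lie algebra and $R(\q)=\dim\fu\cap\p$. This
integer is the first degree in which $A_\q(\lambda)$ has cohomology, so it
depends only on the representation.

\begin{theo}\label{AJ}
Let $\psi_v$ be of the form \textup{(\ref{AJpar})}.
\begin{enumerate}
\item \textup{(\cite{AMR})} The Arthur packet of $\psi_v$ is
$\Pi_{\psi_v}(\G_v^*)$ up to $\tau$, and $\eta_{\psi_v}$ is the restriction to
symmetric functions of the stable character of Adams and Johnson. We keep the
notation $\eta_{\psi_v}$ for the latter.
\item \textup{(\cite{AJ}; see also \cite[\S9]{Ko2}, \cite[\S3.2]{Ta})} If
$\psi_v$ is the image of a parameter $\psi'$ of an endoscopic group, the
transfer of $\eta_{\psi'}$ to $\G_v$ is a linear combination of the characters
of $\Pi_{\psi_v}(\G_v)$.
\item \textup{(Same references.)} In the transfer of $\eta_{\psi_v}$ from
$\G_v^*$ to $\G_v$, the member containing $A_{w\q}(w\lambda)$ has coefficient
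$e\,(-1)^{R(w\q)}$. The constant $e$ is non zero, and is the same for $\psi_v$
and $\tau\psi_v$.
\end{enumerate}
\end{theo}

On the quasi-split group, the members of the packet whose Levi subgroup is
quasi-split form the $L$-packet associated with $\psi_v$ \cite{AJ}. We denote
it by $\Pi^0_{\psi_v}$.

\begin{lemm}\label{twopackets}
Let $D$ be a stable linear combination of the characters of
$\Pi_{\psi_v}(\G^*_v)\cup\Pi_{\tau\psi_v}(\G^*_v)$. Then $D$ is a linear
combination of $\eta_{\psi_v}$ and $\eta_{\tau\psi_v}$.
\end{lemm}

\begin{proof}
Suppose $D\neq0$, and consider the representations in its support whose
Langlands exponent has maximal length. An irreducible character is its
standard character plus standard characters with shorter exponents. So these
representations have the same coefficients in $D$ as their standard modules.
In a stable virtual character, the coefficients of the standard modules are
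constant on $L$-packets \cite[ch.~18]{ABV}. The representations under
consideration therefore form a union of $L$-packets.

Each of these $L$-packets has a member whose standard module is generic. Let
$A_\q(\lambda)$ be a constituent of this member. By \cite[6.16]{VZ}, its
standard module is induced from a discrete series of a group $M$, where $MA$
is the centralizer of a maximal split torus $A$ of $L$. The positive system of
this discrete series is the union of the roots of $\fm\cap\fu$ and of a
positive system of $\fm\cap\fl$. The simple roots of $\fm\cap\fl$ are simple
in this system, and they are compact. But a generic discrete series has no
compact simple root \cite[\S6]{Vo}. So $\fm\cap\fl$ is abelian, $L$ is
quasi-split, and the $L$-packet is $\Pi^0_{\psi_v}$ or $\Pi^0_{\tau\psi_v}$.

Consequently $D$ is determined by its coefficients at one member of each of
these two $L$-packets. If they coincide, the space of all $D$ has dimension
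one. Otherwise it has dimension at most two. In that case $\eta_{\psi_v}$ and
$\eta_{\tau\psi_v}$ are independent, because by the same argument their terms
of maximal length form the distinct packets $\Pi^0_{\psi_v}$ and
$\Pi^0_{\tau\psi_v}$.
\end{proof}

\subsection{A global consequence}
Let $H$ be of type $A$ or $D$, and let $H_1\times H_2$ be an elliptic
endoscopic group of $H$. Let $\psi_1,\psi_2$ be discrete parameters of
$H_1,H_2$. Their image $\psi$ is their sum, after twists by characters in type
$A$. Suppose that $c(\psi)$ is regular. The only eigenvalue of its
infinitesimal character that can be repeated is $0$, twice, in type $D$, and
it occurs an even number of times in each $\psi_i$. So $\psi$ is a discrete
parameter of $H$. If $H(F_{v_0})$ has a compact Cartan subgroup, the summands
displayed in (\ref{AJpar}) are shared out between $\psi_1$ and $\psi_2$. Hence
each $H_i(F_{v_0})$ has a compact Cartan subgroup too.

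The next statement holds for all test functions, symmetric or not.

\begin{prop}\label{support}
Let $H$ be quasi-split of type $A$ or $D$, and let $c$ be regular. Then
$S^H_c=0$ unless $c=c(\psi)$ for a discrete parameter $\psi$. In that case, if
$H(F_{v_0})$ has a compact Cartan subgroup, then for each $f^{v_0}$ the
distribution $f_{v_0}\mapsto S^H_c(f_{v_0}\otimes f^{v_0})$ is a linear
combination of $\eta_{\psi_{v_0}}$ and $\eta_{\tau\psi_{v_0}}$.
\end{prop}

\begin{proof}
We use induction on the rank. Formula (\ref{stf}) for $H$ expresses $S^H_c$ in
terms of $\tr R^H_c$ and of the stable distributions of groups of smaller
rank. The first assertion follows from theorem \ref{AM}(1) and the remarks
above. By the same theorem, the induction hypothesis and theorem \ref{AJ}, the
distribution at $v_0$ is a combination of the characters of
$\Pi_{\psi_{v_0}}\cup\Pi_{\tau\psi_{v_0}}$. It is stable, so lemma
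\ref{twopackets} applies.
\end{proof}

\section{Rational Levi subgroups}\label{sLevi}

We return to the group $\G$ of the introduction and fix $L$. The equivalence
of (ii) and (iii) in theorem \ref{main} is given by the following proposition.

\begin{prop}\label{rational}
The group $L$ is rational if and only if it satisfies \textup{(C)}.
\end{prop}

\subsection{Critical places}
We attach to each finite place $v$ a Levi subgroup $M_v$ of $\G_v^*$.
\begin{itemize}
\item In type $A$, call $v$ \emph{critical} if it splits in $E$, and put
$M_v=\prod_kGL_{km_k}$.
\item In type $D$ with $n_0=0$ and $t=1$, let $\ell$ be the odd $n_i$. Call
$v$ \emph{critical} if $\delta$ is a square in $F_v$, and put
$M_v=GL_\ell\times SO_{2n-2\ell}$.
\item No other place is critical. At a non critical place put $M_v=\G_v^*$.
\end{itemize}
The conjugacy class of $M_v$ is $\tau$-stable, because $\ell$ is odd. There
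are infinitely many non critical places. In the second case this is because
$n$ is odd, so that $\delta$ is totally negative.

Condition (C) is equivalent to the conjunction of the following two.
\begin{enumerate}
\item[(C1)] In type $D$ with $n_0=t=0$, $\delta$ is a square.
\item[(C2)] At each critical place, $\G_v$ has a parabolic $F_v$-subgroup with
Levi factor of type $M_v$.
\end{enumerate}
Indeed, in type $A$ the group $\G_v$ at a critical place is $GL_{n/d_v}$ of a
division algebra of index $d_v$. The algebra $B$ is split at the other places,
so $d$ is the least common multiple of the $d_v$. In type $D$, a Levi factor
$GL_\ell$ with $\ell$ odd forces $B_v$ to be split. The quadratic form at a
critical place then has Witt index $n$ or $n-2$, and $\ell\leq n-2$ unless
$r=1$.

\subsection{Auxiliary fields}\label{fields}
Assume (C). Fix a non critical finite place $u$. Let $\Sigma$ be a finite set
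of finite places containing $u$, the places where $\G$ is not quasi-split, and
in type $A$ at least one critical place.

\emph{Type $A$.} For each $k$ with $m_k>0$ we choose totally real fields
$F\subset F_k\subset F_k'$ with the following properties:
\begin{itemize}
\item $F_k/F$ is cyclic of degree $m_k$, and $[F'_k:F_k]=k$;
\item $F_k'\otimes F_v$ is a field for critical $v\in\Sigma$;
\item the other places of $\Sigma$ split completely in $F_k'$.
\end{itemize}
The field $F_k$ exists because finitely many local degrees of a cyclic
extension can be prescribed \cite[ch.~X]{AT}. The field $F_k'$ exists by weak
approximation and Krasner's lemma. Put $E_k=EF_k$.

\emph{Types $B$, $C$, $D$.} Put $n_i=1$ for $r<i\leq r+n_0$. We choose totally
negative elements $\delta_1,\dots,\delta_{r+n_0}$ of $F$ with the following
properties:
\begin{itemize}
\item in type $D$, $\prod_i\delta_i^{n_i}=\delta$ modulo squares;
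\item no $\delta_i$ is a square at a place of $\Sigma$, with one exception: in
type $D$ with $n_0=0$ and $t=1$, we take $\delta_i=\delta$ for the odd block.
\end{itemize}
If $n_0=0$ and $t\leq1$, the first property follows from (C1) or from the
exceptional choice. In the remaining cases of type $D$, two exponents
$n_i,n_{i'}$ are odd. Once the other elements are chosen, we need
$\delta_i\delta_{i'}=z$ modulo squares, for a given totally positive $z$. As
$F_v^\times/F_v^{\times2}$ has at least four elements, we can take $\delta_i$
outside the classes of $1$ and $z$ at each $v\in\Sigma$, and
$\delta_{i'}=z\delta_i$. Put $E_i=F(\sqrt{\delta_i})$.

\subsection{Proof of proposition \ref{rational}}
Suppose that $L$ comes from an $F$-group $\bL$. In type $A$, consider in
$B\otimes_E\overline F=M_n(\overline F)$ the projector onto the sum of the
blocks of $\bL$ of size $k$. It is fixed by $\Gal(\overline F/E)$. It is
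therefore an idempotent of $B$, and its rank $km_k$ is a multiple of $d$.

In type $D$ with $n_0=0$, choose a maximal $F$-torus of $\bL$. The Galois
group acts on the weights $\pm e_1,\dots,\pm e_n$ by signed permutations, and
the parity of the number of sign changes is $\omega_\delta$. It also permutes
the orbits of the Weyl group of $\bL$. These can be written $\pm I_i$, with
$I_i\subset\{e_1,\dots,e_n\}$ of size $n_i$. If $t=0$, the number of sign
changes is always even, which gives (C1). If $t=1$, the Galois group acts
through $\omega_\delta$ on the central cocharacter of the odd block. At a
critical place this cocharacter is defined over $F_v$, and its centralizer has
type $M_v$. This gives (C2).

Conversely assume (C). Let $\T$ be the product of the norm one tori of the
extensions $EF_k'/F_k'$ in type $A$. In the other types let $\T$ be the
product of the $n_i$-th powers of the norm one tori of the $E_i/F$. The Galois
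action on its characters is a twist, by a cocycle with values in the Weyl
group, of the action defining $\G^*$. So $\T$ is a maximal torus of $\G^*$
\cite{Gi,Ra}.

Its root system contains a Galois stable subsystem $\Phi$ with the same blocks
as $L$. In type $A$, the blocks are the sets of $F$-embeddings of $F'_k$ that
have a given restriction to $F_k$. In the other types, they are the groups of
$n_i$ coordinates for $i\leq r$, and the last $n_0$ coordinates. After
replacing $\T$ by $\tau\T$ if necessary, $\Phi$ is conjugate under the Weyl
group to the root system of $L$.

The torus $\T$ transfers to $\G_v$ at every place. At a real place it is
compact. At a finite place outside $\Sigma$, the group $\G_v$ is quasi-split.
At $v\in\Sigma$ the torus is elliptic in $M_v$, or in
$GL_1^\ell\times SO_{2n-2\ell}$ if $v$ is critical in type $D$. This Levi
subgroup transfers to $\G_v$ by (C2), and elliptic tori transfer to all inner
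forms \cite[\S10]{Ko1}. Moreover $\T$ is anisotropic at $u$, so there is no
global obstruction (\cite[\S6]{Ko1}, \cite[Appendix~A]{PrR}). We may thus
regard $\T$ as an $F$-torus of $\G$.

It remains to obtain the right real conjugacy class. Conjugate $L$ so that it
contains $\T(F_{v_0})$. Its root system is then $w\Phi$, for some $w$
normalizing $\T$ in the simply connected group $\G_{sc}(\C)$. As the Cartan
subgroup is compact, $w^{-1}\overline w$ defines a class in
$H^1(F_{v_0},\T_{sc})$. By \cite[Prop.~6.17]{PlR}, this class comes from a
class in $H^1(F,\T_{sc})$ which is trivial at the other real places. By the
Hasse principle for $\G_{sc}$, the global class is represented by a cocycle
$\sigma\mapsto g^{-1}\sigma(g)$ with $g\in\G_{sc}(\overline F)$. Conjugation
by $g$ is an $F$-embedding of $\T$, and
$g\in\G_{sc}(F_{v_0})\,w\,\T_{sc}(\C)$. The subgroup with maximal torus
$g\T g^{-1}$ and root system $g\Phi$ is then defined over $F$, and its Lie
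algebra at $v_0$ is $G$-conjugate to that of $L$. \qed

\section{Occurrence of the representations $A_\q(\lambda)$}\label{sProof}

By real approximation, $\pi$ occurs for $\G$ if and only if there is a
discrete automorphic representation $\Pi$ of $\G$ which is trivial at the real
places $v\neq v_0$ and such that $\Pi_{v_0}|_G$ contains $\pi$.

\subsection{Proof that (iii) implies (i)}
Let $\pi=A_\q(\lambda)$, with $L$ satisfying (C). We keep the notation of
paragraph \ref{fields}.

\begin{lemm}\label{globalize}
There is a discrete parameter $\psi$ of $\G^*$ with the following properties.
\begin{itemize}
\item Up to $\tau$, the parameter $\psi_{v_0}$ is attached to $(\q,\lambda)$.
\item At the other real places, $\psi_v$ has the infinitesimal character of
the trivial representation.
\item For $v\in\Sigma$, $\psi_v$ satisfies the hypotheses of lemma
\ref{elliptic} with $M=M_v$.
\end{itemize}
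\end{lemm}

\begin{proof}
At each real place $v\neq v_0$, choose a pair $(\q_v,0)$ with the same
$n_0,n_1,\dots,n_r$. We obtain half integers $p_{v,i}$ at all real places, and
the parity of $2p_{v,i}$ depends only on $n_i$.

Let $K/K^+$ be a CM extension. Fix a power of its quadratic character and a
unitary Hecke character $\chi^0$ of $K$ extending that power. The other such
extensions are the $\chi(z)=\chi^0(z)\xi(z/\overline z)$, where $\xi$ is an
automorphic character of the norm one torus. A product of maximal compact
subgroups of this torus, over finitely many places, injects into its
automorphic quotient. So $\xi$ can be prescribed on these subgroups at the
places above $\infty$ and $\Sigma$. In particular the components of $\chi$ at
infinity can be any $\chi_p$ with $2p$ of the fixed parity.

In type $A$, apply this to $E_k/F_k$. Choose $\chi$ so that:
\begin{itemize}
\item its components above a real place $v$ are the $\chi_{p_{v,i}}$ with
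$n_i=k$;
\item at a critical $v\in\Sigma$, its component has trivial stabilizer in
$\Gal(F_k/F)$;
\item at the other $v\in\Sigma$, its $m_k$ components are distinct.
\end{itemize}
Let $\mu_k$ be its automorphic induction to $GL_{m_k}$ over $E$ \cite{AC,He}.
It is conjugate self-dual. It is supercuspidal at the critical places of
$\Sigma$, hence cuspidal. Its parameter at $v_0$ is a sum of distinct
characters of sign $(-1)^{n-k}$, so this is the sign of $\mu_k$
\cite[\S2.4]{Mok}. We take $\psi=\boxplus_k\,\mu_k\boxtimes\sigma_k$.

In the other types, apply the construction to $E_i/F$ for $i\leq r$, with
components $\chi_{p_{v,i}}$ at infinity. Let $\mu_i$ be the induced
representation of $GL_2$ over $F$. We arrange that, for each $v\in\Sigma$, the
parameters of those $\mu_{i,v}$ for which $E_{i,v}$ is a field are irreducible
and pairwise distinct. Then $\mu_i$ is cuspidal, since $E_{i,u}$ is a field.
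Its central character is $\omega_{\delta_i}^{2p_{v_0,i}+1}$. So
$\mu_i\boxtimes\sigma_{n_i}$ is symplectic in type $B$. In types $C$ and $D$
it is orthogonal, with determinant $\omega_{\delta_i}^{n_i}$. We take
$$\psi=\psi^0\boxplus\mu_1\boxtimes\sigma_{n_1}\boxplus\dots\boxplus
\mu_r\boxtimes\sigma_{n_r},$$
where $\psi^0$ is $\sigma_{2n_0}$ in type $B$,
$\omega\boxtimes\sigma_{2n_0+1}$ in type $C$, and
$\sigma_{2n_0-1}\boxplus\omega$ in type $D$. The quadratic character $\omega$
is chosen to give the right determinant. In type $D$ with $n_0=0$ there is no
$\psi^0$, and the determinant is $\omega_\delta$ by the choice of the
$\delta_i$.

At a non critical $v\in\Sigma$, the parameter $\psi_v$ is a sum of distinct
irreducible representations of the right sign. At a critical $v\in\Sigma$ in
type $A$, it is a sum of irreducible representations of dimensions $km_k$. At
a critical $v\in\Sigma$ in type $D$, the odd block becomes
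$(\nu\oplus\nu^{-1})\otimes\sigma_\ell$ with $\nu$ unitary, and the other
blocks are irreducible, orthogonal and distinct. This gives the last property.
\end{proof}

We now choose a test function $f_v$ at each $v\neq v_0$. Its transfer $f_v^*$
to $\G^*_v$ will be symmetric and will satisfy $\eta_{\psi_v}(f_v^*)\neq0$.

At a real place take $f_v=1$. The transfer is symmetric. The packet of
$\psi_v$ on the compact group consists of the trivial representation, so
theorem \ref{AJ}(3) gives the non vanishing. At a finite place outside
$\Sigma$ we have $\G_v=\G_v^*$. There we take any symmetric function on which
$\eta_{\psi_v}$ is non zero, and the unit of the spherical Hecke algebra at
almost all places.

Let $v\in\Sigma$. By lemma \ref{elliptic}, $\eta_{\psi_v}$ is a non zero
constant on some non empty, compact open, $\tau$-stable set $\mathcal U$ of
strongly regular stable classes which are elliptic in $M_v$. These classes
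transfer to $\G_v$ by (C2). Take $f_v$ supported in the regular set, with
orbital integrals constant on each stable class, and with stable orbital
integrals equal to the characteristic function of $\mathcal U$. The two
required properties follow, the second from the Weyl integration formula.

The function $f_u$ is stabilizing. Indeed it is supported on elements whose
centralizer $T$ is anisotropic. Let $H\neq\G^*$ be an elliptic endoscopic
group. Its defining element $s$ is not central, and the group of Galois
invariants of $\widehat T/Z(\widehat\G)$ is finite. So $s$ gives a non trivial
character of the group of conjugacy classes in such a stable class. The
corresponding $\kappa$-orbital integrals of $f_u$ vanish, and we may take
$f_u^H=0$. With $c=c(\psi)$, formula (\ref{stf}) becomes
$$\tr R_c^\G(f_{v_0}\otimes f^{v_0})=\Lambda(f^*_{v_0}),\qquad\text{where }
\Lambda(h)=S_c^{\G^*}(h\otimes f^{*,v_0}).$$

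The distribution $S^{\G^*}_c$ is stable and is invariant under the
$F$-automorphism $\tau$. Since $f^{*,v_0}$ is symmetric, $\Lambda$ is
$\tau$-invariant. It can therefore be computed on the symmetrization of $h$.
Theorem \ref{AM}(2) gives
$$\Lambda=a\,(\eta_{\psi_{v_0}}+\eta_{\tau\psi_{v_0}}),\qquad a\neq0.$$
One of the two packets on $\G_{v_0}$ has a member $\widetilde\pi$ whose
restriction to $G$ contains $\pi$. If $\widetilde\pi$ lies in both, its two
coefficients are equal by theorem \ref{AJ}(3). So $\widetilde\pi$ has a non
zero coefficient in the distribution
$f_{v_0}\mapsto\tr R_c^\G(f_{v_0}\otimes f^{v_0})$. By linear independence of
characters, $R^\G_c$ has a constituent $\Pi$ with $\Pi_{v_0}=\widetilde\pi$
and $\tr\Pi^{v_0}(f^{v_0})\neq0$. Since $f_v=1$ at the other real places,
$\Pi$ is trivial there. Hence $\pi$ occurs. \qed

\subsection{Transfer and inversion}
In type $D$ we use the map $x\mapsto x^{-1}$ as a substitute for the outer
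automorphism.

\begin{lemm}\label{inversion}
Let $\G$ be of type $D$. Let $H=H_1\times H_2$ be an elliptic endoscopic
group, with $H_1$ of odd rank and $H_2$ of even rank, possibly zero. If
$f_v(x^{-1})=f_v(x)$, then $f_v^H$ is symmetric in the variable of $H_1$.
\end{lemm}

\begin{proof}
We first show that $\Delta(y^{-1},x^{-1})=\Delta(y,x)$ for matching strongly
regular elements $y\in H(F_v)$ and $x\in\G(F_v)$. The quotient of the two
sides is a relative transfer factor \cite[\S3]{LS}. It can be computed with
the same embedding of tori for the two pairs. The term $\Delta_{III_1}$ is
then $1$, and the other terms do not involve the inner twist. So we may
suppose that $\G_v=SO(V)$ is quasi-split. In that case Waldspurger's formula
\cite[1.10]{Wa} shows that the factor of a matching pair depends only on the
classes of $y$ and $x$ under the full orthogonal groups. Inversion does not
change these classes.

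It follows that the stable orbital integrals of $f^H_v$ are invariant under
$y\mapsto y^{-1}$. On the stable classes of $SO_{2m}$, inversion acts as
$\tau^m$. So on $H$ it acts as $\tau\times1$.
\end{proof}

\subsection{Proof that (i) implies (iii)}
Only types $A$ and $D$ need a proof. Let $\Pi$ be as at the beginning of the
section, and let $c=c(\Pi)$, which is regular.

Only finitely many irreducible representations of $\G(F_{v_0})$ have the
infinitesimal character prescribed by $c$. Choose a function $h$ with trace
$1$ on $\Pi_{v_0}$ and trace $0$ on the others. Put $f_{v_0}=h$ in type $A$,
and $f_{v_0}(x)=h(x)+h(x^{-1})$ in type $D$. Among these representations,
$f_{v_0}$ has non zero trace only on $\Pi_{v_0}$ and, in type $D$, on its
contragredient. These traces are positive. Put $f_v=1$ at the other real
places. At a finite place let $f_v$ be the characteristic function of a
compact open subgroup fixing a non zero vector of $\Pi_v$, hyperspecial for
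almost all $v$. Then $\tr R^\G_c(f)>0$.

By (\ref{stf}) and proposition \ref{support}, there are $H=H_1\times H_2$ and
discrete parameters $\psi_1,\psi_2$ such that
\begin{equation}\label{nonzero}
\bigl(S^{H_1}_{c(\psi_1)}\otimes S^{H_2}_{c(\psi_2)}\bigr)(f^H)\neq0.
\end{equation}
Let $\psi=\boxplus_j\,\mu_j\boxtimes\sigma_{k_j}$ be their image, a discrete
parameter of $\G^*$. By proposition \ref{support} and theorem \ref{AJ}(2),
$f_{v_0}$ has non zero trace on a member of the packet of $\psi_{v_0}$ or of
$\tau\psi_{v_0}$. The contragredient of $A_\q(\lambda)$ is
$A_{\overline\q}(-\lambda)$, with the same Levi subgroup. So $\pi$ has a
presentation whose integers $n_0,\dots,n_r$ are those of $\psi_{v_0}$ in
(\ref{AJpar}). We show that its Levi subgroup satisfies (C1) and (C2).

Suppose that $n_0=t=0$ in type $D$. Then every $k_j$ is even, so the
determinant $\omega_\delta$ of $\psi$ is trivial. This proves (C1).

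Suppose that (C2) fails at a critical place $v$. Then no maximal torus of
$M_v$ transfers to $\G_v$, since the centralizer of the image of the split
centre of $M_v$ would be a Levi subgroup of type $M_v$. So the stable orbital
integrals of $f_v^H$ vanish at the elements whose image in $\G^*_v$ is
conjugate into $M_v$.

In type $A$, the summands of $\psi$ with $k_j=k$ have total dimension $km_k$.
At the place $v$, the character $\eta_{\psi_{1,v}}\otimes\eta_{\psi_{2,v}}$ is
induced from the Levi subgroup with one block for each summand of $\psi$. That
subgroup is conjugate into $M_v$. So the character vanishes on $f^H_v$, and
theorem \ref{AM}(2) contradicts (\ref{nonzero}).

In type $D$ we have $n_0=0$ and $t=1$. The summands of $\psi$ with $k_j$ odd
add up to $\mu\boxtimes\sigma_\ell$, where $\mu$ has dimension $2$. Either
$\mu$ is cuspidal and orthogonal, or it is a sum of two quadratic characters.
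In both cases $\mu\boxtimes\sigma_\ell$ lies entirely in one of
$\psi_1,\psi_2$, since these have even dimension. Say it lies in $\psi_1$.
Every other summand has $k_j$ even and $\mu_j$ symplectic, so it has trivial
determinant and dimension divisible by $4$. Hence $H_1$ has odd rank, $H_2$
has even rank, and $\mu$ has determinant $\omega_\delta$.

Each local component of $f$ is invariant under inversion. By lemma
\ref{inversion}, $f^H$ is symmetric in the first variable at every place. We
can therefore apply theorem \ref{AM}(2) to the first factor in
(\ref{nonzero}). At the critical place $v$, the parameter of $\mu$ takes its
values in $SO_2(\C)$. So $\psi_{1,v}$ factors through a Levi subgroup $M_1$ of
$H_1$ of the form $GL_\ell\times SO_{2m}$. By (P1), $\eta_{\psi_{1,v}}$ is
supported on the classes that meet $M_1$. The images of the regular elements
of $M_1\times H_2$ are conjugate into $M_v$. Thus, when $\eta_{\psi_{1,v}}$ is
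applied to the first variable of $f_v^H$, the result is a function on
$H_2(F_v)$ whose stable orbital integrals all vanish. As
$S^{H_2}_{c(\psi_2)}$ is stable, this contradicts (\ref{nonzero}). The proof
of theorem \ref{main} is complete. \qed

\section{Geometric applications}

\subsection{The first non trivial degree}
In this section $\G$ is anisotropic, which is automatic if $F\neq\Q$. Let
$X=G/K$ be the symmetric space and $\Gamma$ a torsion free congruence
subgroup. Matsushima's formula \cite[ch.~VII]{BW} is
$$H^*(\Gamma\bk X,\C)=\bigoplus_{\pi=A_\q(0)}
H^*(\mathfrak g,K;\pi)^{\oplus m(\pi,\Gamma)}.$$
The trivial representation contributes the invariant forms.

\begin{coro}
Let $R$ be the least degree in which some congruence quotient of $X$ has
cohomology that does not come from invariant forms. Then $2R$ is the least
positive codimension of the fixed set in $X$ of an $F$-torus of $\G$ which is
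compact at $v_0$.
\end{coro}

\begin{proof}
Up to conjugacy, the rational groups $L$ are the centralizers of these tori.
The fixed set of such a torus is the symmetric space of $L$, and its
codimension is $2R(\q)$. The representation $A_\q(0)$ is non trivial exactly
when $R(\q)>0$, and its cohomology starts in degree $R(\q)$. We conclude by
theorem \ref{main}.
\end{proof}

\begin{exem}
Let $G=SO_0(2n-2,2)$, so that $X$ has complex dimension $2n-2$. The algebras
$\q$ that give holomorphic forms of degree $n-1$ all have $L=U(n-1,1)$. So
such forms exist on some congruence quotient if and only if $U(n-1,1)$ is
rational. For $n$ even this means that $\delta$ is a square. For $n$ odd it
means that $\G$ is split at every finite place where $\delta$ is a square.
\end{exem}

\subsection{Ball quotients}

\begin{proof}[Proof of theorem \ref{ball}]
The primitive cohomology of type $(p,q)$ has dimension $m(\pi_{p,q},\Gamma)$,
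for a single representation $\pi_{p,q}$ \cite[ch.~VI]{BW}. Its presentations
are given by the ordered sequences of blocks of the following form: compact
blocks of total size $p$, then $U(j-1,1)$, then compact blocks of total size
$q$. In such a sequence $m_j\leq 1+\lfloor p/j\rfloor+\lfloor q/j\rfloor$.
Condition (C) requires $m_j$ to be a positive multiple of $d/\gcd(d,j)$. So
the inequality of (1) is necessary.

Suppose that it holds. If $j\geq2$, take $m_j=d/\gcd(d,j)$ and let all the
other blocks have size $1$. Then $jm_j=\lcm(d,j)$ and $m_1=n-\lcm(d,j)$ are
multiples of $d$. If $j=1$, take all blocks of size $1$. In both cases (C)
holds. This proves (1).

For fixed $k$, the left side of the inequality is largest at $(p,q)=(k,0)$,
where it equals $\lfloor n/j\rfloor$. This gives the first equivalence in (2).
If $\lcm(d,j)\leq n$, there is a rational $L$ which is the product of
$U(j-1,1)$ and a compact group. Its symmetric space gives a compact totally
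geodesic complex submanifold of codimension $k$.

Conversely, suppose that $\Gamma\bk X$ contains such a submanifold. We may
assume $j\geq2$. After conjugation, $\Gamma$ meets $U(j-1,1)\times U(k)$ in a
lattice. Let $C$ be the $E$-subalgebra of $B$ generated by this lattice. By
the Borel density theorem,
$$M_j(\C)\times0\ \subset\ C\otimes_E\C\ \subset\ M_j(\C)\times M_k(\C).$$
Consider the central idempotents $e$ of $C\otimes_E\C$ that have rank $j$ in
$M_n(\C)$ and satisfy $e(C\otimes_E\C)\simeq M_j(\C)$. There is at least one.
They are mutually orthogonal, and they are permuted by the automorphisms of
$\C$ over $E$. Their sum is therefore a non zero idempotent of $B$. Its rank
is a multiple of both $j$ and $d$, and is at most $n$. Hence
$\lcm(d,j)\leq n$.
\end{proof}

\begin{exem}
Let $n=6$, so that the ball has dimension $5$. For $d=2$, primitive cohomology
of positive degree appears exactly in degrees $2,3,4,5$. In degree $3$ it has
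only the types $(3,0)$ and $(0,3)$. For $d=3$ it appears exactly in degrees
$3,4,5$, and all four types appear in degree $3$.
\end{exem}

\begin{thebibliography}{AGIKMS}

\bibitem[ABV]{ABV} J.~Adams, D.~Barbasch, D.~Vogan, \emph{The Langlands
classification and irreducible characters for real reductive groups}, Progr.
Math. 104, Birkh\"auser, 1992.

\bibitem[AJ]{AJ} J.~Adams, J.~Johnson, Endoscopic groups and packets of
non-tempered representations, \emph{Compositio Math.} 64 (1987).

\bibitem[AMR]{AMR} N.~Arancibia, C.~M\oe glin, D.~Renard, Paquets d'Arthur des
groupes classiques et unitaires, \emph{Ann. Fac. Sci. Toulouse} 27 (2018).

\bibitem[Ar1]{Ar1} J.~Arthur, The $L^2$-Lefschetz numbers of Hecke operators,
\emph{Invent. Math.} 97 (1989).

\bibitem[Ar2]{Ar2} J.~Arthur, A stable trace formula III, \emph{Ann. of Math.}
158 (2003).

\bibitem[Ar3]{Ar3} J.~Arthur, \emph{The endoscopic classification of
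representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and
the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[AT]{AT} E.~Artin, J.~Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha,
A.~M\'\i nguez, S.~W.~Shin, Local intertwining relations and co-tempered
$A$-packets of classical groups, arXiv:2410.13504.

\bibitem[BC]{BC} N.~Bergeron, L.~Clozel, Sur la cohomologie des vari\'et\'es
hyperboliques de dimension 7 trialitaires, \emph{Israel J. Math.} 222 (2017).

\bibitem[BMM]{BMM} N.~Bergeron, J.~Millson, C.~M\oe glin, The Hodge conjecture
and arithmetic quotients of complex balls, \emph{Acta Math.} 216 (2016).

\bibitem[BW]{BW} A.~Borel, N.~Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

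\bibitem[Cl]{Cl} L.~Clozel, On the cohomology of Kottwitz's arithmetic
varieties, \emph{Duke Math. J.} 72 (1993).

\bibitem[Co]{Co} M.~Cossutta, Theta lifting for some cohomologicaly induced
representations, arXiv:0909.3360.

\bibitem[Gi]{Gi} P.~Gille, Type des tores maximaux des groupes semi-simples,
\emph{J. Ramanujan Math. Soc.} 19 (2004).

\bibitem[HD]{HD} C.~Halleck-Dub\'e, The weighted fundamental lemma for
non-split groups, arXiv:2611.26750.

\bibitem[He]{He} G.~Henniart, Induction automorphe globale pour les corps de
nombres, \emph{Bull. Soc. Math. France} 140 (2012).

\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'\i nguez, S.~W.~Shin, P.-J.~White,
Endoscopic classification of representations: inner forms of unitary groups,
arXiv:1409.3731.

\bibitem[Ko1]{Ko1} R.~Kottwitz, Stable trace formula: elliptic singular terms,
\emph{Math. Ann.} 275 (1986).

\bibitem[Ko2]{Ko2} R.~Kottwitz, Shimura varieties and $\lambda$-adic
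representations, in \emph{Automorphic forms, Shimura varieties, and
$L$-functions I}, Academic Press, 1990.

\bibitem[La]{Lab} J.-P.~Labesse, \emph{Cohomologie, stabilisation et
changement de base}, Ast\'erisque 257, 1999.

\bibitem[LS]{LS} R.~Langlands, D.~Shelstad, On the definition of transfer
factors, \emph{Math. Ann.} 278 (1987).

\bibitem[Li]{Li} J.-S.~Li, Non-vanishing theorems for the cohomology of
certain arithmetic quotients, \emph{J. Reine Angew. Math.} 428 (1992).

\bibitem[Mo]{Mok} C.~P.~Mok, \emph{Endoscopic classification of
representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235,
2015.

\bibitem[PlR]{PlR} V.~Platonov, A.~Rapinchuk, \emph{Algebraic groups and
number theory}, Academic Press, 1994.

\bibitem[PrR]{PrR} G.~Prasad, A.~Rapinchuk, Local-global principles for
embedding of fields with involution into simple algebras with involution,
\emph{Comment. Math. Helv.} 85 (2010).

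\bibitem[Ra]{Ra} M.~S.~Raghunathan, Tori in quasi-split groups, \emph{J.
Ramanujan Math. Soc.} 19 (2004).

\bibitem[Ro]{Ro} J.~Rogawski, \emph{Automorphic representations of unitary
groups in three variables}, Ann. of Math. Studies 123, 1990.

\bibitem[Ta]{Ta} O.~Ta\"\i bi, Arthur's multiplicity formula for certain inner
forms of special orthogonal and symplectic groups, \emph{J. Eur. Math. Soc.}
21 (2019).

\bibitem[Vo]{Vo} D.~Vogan, Gelfand--Kirillov dimension for Harish-Chandra
modules, \emph{Invent. Math.} 48 (1978).

\bibitem[VZ]{VZ} D.~Vogan, G.~Zuckerman, Unitary representations with non-zero
cohomology, \emph{Compositio Math.} 53 (1984).

\bibitem[Wa]{Wa} J.-L.~Waldspurger, Les facteurs de transfert pour les groupes
classiques: un formulaire, \emph{Manuscripta Math.} 133 (2010).

\end{thebibliography}

\end{document}
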